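\documentclass[letterpaper,10pt,oneside,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage[DIV=12]{typearea}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

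\begin{document}
\title{KPZ fixed point limit of the $q$-Hahn PushTASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $q$-Hahn PushTASEP of Corwin, Matveev, and Petrov converges to the KPZ fixed point. The convergence holds for all parameters at which the particles move, in every direction of the rarefaction fan, for arbitrary upper semicontinuous initial profiles of at most linear growth, and jointly at several times. It also holds for a 4-parameter extension of the process.

In part of the parameter range the dynamics admits no order-preserving coupling. We replace monotonicity by an exact self-duality: up to explicit independent noise, the process has the time reversal symmetry of last passage percolation.
\end{abstract}

\section{Introduction}

Driven particle systems on the line are expected to share one scaling limit, the KPZ fixed point. This Markov process was constructed from the TASEP in \cite{MQR21} and is described variationally by the directed landscape \cite{DOV22}, \cite{NQR20}. The Tracy--Widom and Baik--Rains laws and the Airy processes are its marginals for special initial data. Convergence from general initial data is known for determinantal models \cite{MQR21}, \cite{DV21b}, for the KPZ equation and certain polymers \cite{QS23}, \cite{Vir20}, \cite{Zha25}, and for the ASEP and the stochastic six vertex model \cite{ACH24a}, \cite{ACH24b}. It is expected throughout the hierarchy of higher spin vertex models \cite[Section 1.3]{ACS26}.

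The \emph{$q$-Hahn PushTASEP} was introduced in \cite{CMP21} as a common generalization of the known integrable systems with pushing. That paper proves a duality relation and formulas for the finitely many $q$-moments which exist. It conjectures a Fredholm determinant for the step initial configuration and predicts KPZ behavior. The determinant was established in \cite{BMP21}, where the process was also embedded into a 4-parameter vertex model. One-point asymptotics for the degenerate case $\nu=0$, the geometric $q$-PushTASEP, were obtained in \cite{Vet22}.

We prove that the $q$-Hahn PushTASEP and a 4-parameter extension of it converge to the KPZ fixed point from general initial data (Theorem \ref{thm:main}). The GUE Tracy--Widom limit predicted in \cite{CMP21} is the case of one point, one time, and the step configuration.

The main obstacle is that the dynamics need not be monotone. The non-determinantal models listed above can all be coupled so that ordered height functions stay ordered, and this is how one passes from solvable initial data to general ones. For $q<\nu\le\sqrt q$ the $q$-Hahn PushTASEP has no such coupling (Remark \ref{rmk:nonmonotone}). As far as we know, this is the first convergence theorem, with fixed parameters and general deterministic data, for a system that is neither determinantal nor order-preserving. Our substitute for a coupling is the identity
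\begin{equation}\label{intro_duality}
\max_n\bigl(h_n(t)+\tilde h_{N-n}(0)+\chi_n\bigr)\ \overset{d}{=}\
\max_n\bigl(h_n(0)+\tilde h_{N-n}(t)+\chi_n\bigr),
\end{equation}
where $h,\tilde h$ are two copies of the process with arbitrary initial data and the $\chi_n$ are explicit i.i.d.\ variables (Theorem \ref{thm:duality}). The right-hand side is increasing in $h(0)$, so the left-hand side is stochastically increasing in $h(0)$ too. Self-dualities with $q$-Pochhammer kernels are known for several systems without pushing \cite{CFG20}, \cite{FKZ22}.

To identify the limit we follow the idea of Vir\'ag \cite{Vir20} that one-point Baik--Ben Arous--P\'ech\'e (BBP) laws determine the KPZ fixed point. His argument is written for polymers, and we adapt it so that it needs only \eqref{intro_duality}. The BBP asymptotics come from a determinant of the free fermion type of \cite{IMS22}. For $\nu>0$ the Schur measure behind it is in general signed. We find descent contours for all parameters at once by writing the action as a positive mixture of elementary functions (Lemma \ref{lemma:contours}).

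Convergence is proved in the hypograph topology and for finite-dimensional distributions. We do not address locally uniform convergence, or the beta limit $q\to1$ of \cite{CMP21}.

\subsection*{Outline}
Section \ref{sec:model} defines the process and states the main theorem. Section \ref{sec:duality} contains the self-duality and the Fredholm determinant, and Section \ref{sec:asymptotics} the one-point asymptotics. In Section \ref{sec:comparison} we turn the duality into comparison and tail estimates. The theorem is proved in Section \ref{sec:convergence}. Basic properties of the transition weights are checked in Appendix \ref{sec:weights}.

\section{$q$-Hahn PushTASEP and its scaling limit}\label{sec:model}

\subsection{Definition and basic properties}

We abbreviate $(a)_n=(a;q)_n$ and encode particle positions $x_n$ by the heights $h_n=-x_n-n$. A \emph{configuration} is a nondecreasing sequence $h\colon\Z\to\Z\cup\{-\infty\}$ which is finite exactly on a half-line $\{n\ge n_0\}$. The particle $n_0$ is the \emph{first} one. The \emph{step configuration at $n_0$} has $h_n=0$ for $n\ge n_0$.

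Fix $q,\mu\in(0,1)$ and two more parameters in one of the ranges
\begin{equation}\label{parameters}
\textnormal{(I)}\quad 0\le\nu<1,\quad 0\le\kappa<\mu,\quad \kappa\nu\le q;
\qquad\qquad
\textnormal{(II)}\quad -1<\nu,\kappa\le0 .
\end{equation}
The $q$-beta-binomial and $q$-hypergeometric weights are
\[
\varphi_{Q,a,b}(p\mid\ell)=a^p\frac{(b/a;Q)_p(a;Q)_{\ell-p}(Q;Q)_\ell}{(b;Q)_\ell(Q;Q)_p(Q;Q)_{\ell-p}},
\qquad
\psi_{a,b}(m)=\mu^m\frac{(a)_m(b)_m}{(q)_m}\,\frac{(\mu)_\infty(\mu abq^m)_\infty}{(\mu a)_\infty(\mu b)_\infty}.
\]
Both sum to one \cite[Appendix A]{CMP21}. In one time step $h\to h'$ the heights are updated in increasing order of $n$. Given the gap $g=h_n-h_{n-1}$ and the previous jump $\ell=h'_{n-1}-h_{n-1}$, the jump $L=h_n'-h_n$ has distribution
\begin{equation}\label{weights}
\mathbf P_{\ell,g}(L)=\sum_{p=0}^{\min(\ell,L)}\varphi_{q^{-1},q^g,\mu\nu q^{g-1}}(p\mid\ell)\,\psi_{\kappa q^p/\mu,\,\nu q^g}(L-p).
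\end{equation}
For the first particle we put $\ell=0$ and $g=\infty$.

For $\kappa=\nu$ this is the $q$-Hahn PushTASEP. Conditions \eqref{parameters} then cover the whole range $-1<\nu\le\min(\mu,\sqrt q)$ of \cite{CMP21} except $\nu=\mu$, where no particle ever moves.

Let $\xi=L-(\ell-g)^+$, so that $h'_n=\max(h'_{n-1},h_n)+\xi$. Define two distributions on $\Z_{\ge0}$, the first for $0<z<1$ and the second for $z>\mu$:
\[
\pi_z(g)=z^g\frac{(\nu)_g}{(q)_g}\frac{(z)_\infty}{(\nu z)_\infty},\qquad
\pi'_z(\ell)=\Bigl(\frac\mu z\Bigr)^{\ell}\frac{(\kappa/\mu)_\ell}{(q)_\ell}\frac{(\mu/z)_\infty}{(\kappa/z)_\infty}.
\]

\begin{lemma}\label{lemma:weights}
\begin{enumerate}[\rm(a)]
\item Under \eqref{parameters}, $\mathbf P_{\ell,g}$ is a probability distribution supported on $\xi\ge0$.
\item The weights are holomorphic in the bidisc $|\mu|,|\kappa|<1$. On a compact subset where $|\mu|<\theta$ they satisfy $|\mathbf P_{\ell,g}(L)|\le C\theta^{\xi}$, uniformly in $\ell,g$. At $\mu=\kappa=0$ they vanish to order at least $(L-\ell)^+$.
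\item For $\ell\ge g$, the law of $\xi$ is within $Cq^{\ell-g}$ of $\pi_\mu$ in total variation. The constant is locally uniform in $\mu$.
\item Let $\mu<z<1$. If $g\sim\pi_z$ and $\ell\sim\pi'_z$ are independent, then $(g-\ell+L,L)\overset d=(g,\ell)$.
\end{enumerate}
\end{lemma}
The proof is in Appendix \ref{sec:weights}.

\begin{remark}\label{rmk:nonmonotone}
For $\kappa>q$ no coupling preserves the order of heights. Start from $(h_1,h_2)=(0,0)$ and from $(0,1)$. The two copies of $h_1'$ have the same law, so they coincide in any ordered coupling. Given $h_1'=1$, the height $h_2'$ takes its least value $1$ with probability $\mathbf P_{1,0}(1)$ in the lower system and $\mathbf P_{1,1}(0)$ in the upper one. But \eqref{weights} gives $\mathbf P_{1,1}(0)=\frac{1-q}{1-\kappa}\mathbf P_{1,0}(1)>\mathbf P_{1,0}(1)$.
\end{remark}

\subsection{Scaling limit}

Fix $z\in(\mu,1)$ and set
\[
A(u)=\log\frac{(\nu ze^u)_\infty}{(ze^u)_\infty},\quad
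B(u)=\log\frac{(\mu e^{-u}/z)_\infty}{(\kappa e^{-u}/z)_\infty},\quad
\alpha=A'(0),\quad\beta=B'(0),\quad\rho=-\frac{B''(0)}{A''(0)}.
\]
Then $\alpha$ and $A''(0)$ are the mean and variance of $\pi_z$, while $\beta$ and $-B''(0)$ are those of $\pi'_z$. As $z$ varies, the characteristic direction $\rho$ takes all values in $(0,\infty)$. The function
\[
S(u)=\rho\bigl(A(u)-A(0)-\alpha u\bigr)+B(u)-B(0)-\beta u=\tfrac13\gamma u^3+O(u^4)
\]
defines $\gamma$, which is positive by Lemma \ref{lemma:contours}. For $\eps>0$ and $\tau\ge0$ put $\delta=A''(0)\eps^2/2$, $t=\lfloor\tau/(\gamma\eps^3)\rfloor$, and
\[
\fh^\eps_\tau(\delta n)=\eps\bigl(h_{n+\lfloor\rho t\rfloor}(t)-\alpha(n+\lfloor\rho t\rfloor)-\beta t\bigr).
\]
Interpolate linearly, with the value $-\infty$ to the left of the first particle.

Let UC be the space of upper semicontinuous functions $\R\to[-\infty,\infty)$ with the hypograph topology. Thus $\ff^\eps\to\ff$ means that for every $x$ we have $\limsup\ff^\eps(x^\eps)\le\ff(x)$ whenever $x^\eps\to x$, and $\ff^\eps(x^\eps)\to\ff(x)$ for some such sequence. The \emph{KPZ fixed point} started from $\fh_0$ is
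\[
\fh_\tau(y)=\sup_x\bigl(\fh_0(x)+\mathcal L(x,0;y,\tau)\bigr),
\]
where $\mathcal L$ is the directed landscape. It is a Markov process and is continuous in $y$ for $\tau>0$. We also use that $\mathcal L(x,0;y,\tau)$ is continuous in $(x,y)$, differs from $-(x-y)^2/\tau$ by a term of sublinear growth, and is invariant in law under $(x,y)\mapsto(-y,-x)$ \cite{DOV22}, \cite{MQR21}.

\begin{theorem}\label{thm:main}
Assume \eqref{parameters} and let $z\in(\mu,1)$. Suppose that the initial configurations satisfy $\fh_0^\eps(x)\le C(1+|x|)$, and that $\fh_0^\eps\to\fh_0\not\equiv-\infty$ in \textup{UC} as $\eps\to0$. Then for all $0<\tau_1<\dots<\tau_m$,
\[
(\fh^\eps_{\tau_1},\dots,\fh^\eps_{\tau_m})\to(\fh_{\tau_1},\dots,\fh_{\tau_m})
\]
in distribution in $\textup{UC}^m$, jointly with the values of these functions at any finitely many points.
\end{theorem}

The step configuration gives the parabolic Airy$_2$ process. Now place the first particle at $-M$, where $\eps^2M\to\infty$. The flat configuration $h_n=\lfloor\alpha n\rfloor$ gives the Airy$_1$ process and GOE Tracy--Widom fluctuations. Independent $\pi_z$ gaps with $h_0=0$ give, after conditioning on the initial data, the stationary KPZ fixed point and the Baik--Rains law.

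\section{Duality and contour integrals}\label{sec:duality}

In this section $\mu,\kappa$ may be complex, and $\E$ denotes summation against the weights \eqref{weights}. Only finitely many $q$-moments converge, and we get around this as follows. Let $T$ be the transition operator of $N$ particles. By Lemma \ref{lemma:weights}(b):
\begin{itemize}
\item[$(\star)$] If $\Psi$ is bounded, $T\Psi(h)$ is holomorphic in the bidisc. If $\Psi$ is a polynomial in the $q^{-h_n}$, it is holomorphic near $\mu=\kappa=0$. In both cases each Taylor coefficient at the origin is a \emph{finite} linear combination of values of $\Psi$, with coefficients not depending on $\Psi$.
\end{itemize}

\subsection{Action on polynomials}

Put $X_n=q^{-h_n}$, so that $X_n=0$ to the left of the first particle, and let
\[
U_\mu(Y;X_{n-1},X_n)=\frac{(\mu\nu YX_{n-1})_\infty\,(qYX_n)_\infty}{(qYX_{n-1})_\infty\,(\mu YX_n)_\infty}.
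\]
For $\kappa=\nu$ the next lemma is the main identity of \cite{CMP21}, written as a generating function.

\begin{lemma}\label{lemma:local}
Sum over the jump of the $n$-th particle only. Then
$\E\,U_\mu(Y;X'_{n-1},X'_n)=U_\kappa(Y;X_{n-1},X_n)$, in the sense that the coefficients of $Y^k$ agree when $|\mu|<q^k$.
\end{lemma}
\begin{proof}
We first show that, in the same sense,
\begin{equation}\label{psi_identity}
\sum_{m\ge0}\psi_{a,b}(m)\frac{(q^{1-m}Y)_\infty}{(\mu q^{-m}Y)_\infty}=\frac{(\mu abY)_\infty(qY)_\infty}{(\mu aY)_\infty(\mu bY)_\infty}.
\end{equation}
Heine's transformation \cite[(III.2)]{GR04} gives
\[
\sum_m\psi_{a,b}(m)q^{-km}=\frac1{(\mu q^{-k})_k}\sum_{r=0}^k\frac{(q^{-k})_r(b)_r}{(q)_r}(\mu a)^r(\mu bq^{r-k})_{k-r}.
\]
Multiplying by $\prod_{j=1}^k(\mu-q^j)/(q)_k$, we see that the coefficient of $Y^k$ on the left of \eqref{psi_identity} is
\[
\sum_{r=0}^k\frac{(b)_r(\mu a)^r}{(q)_r}\,\frac{\prod_{j=1}^{k-r}(\mu b-q^j)}{(q)_{k-r}}.
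\]
By the $q$-binomial theorem this is also the coefficient on the right.

The case $b=0$ proves the lemma for the first particle. For the others put $x=YX_{n-1}$ and $Q=q^{-1}$, and fix $p$ in \eqref{weights}. By \eqref{psi_identity}, the sum of $(qYX_n')_\infty/(\mu YX'_n)_\infty$ against $\psi$ is
\[
\frac{(\kappa\nu x)_\infty(qYX_n)_\infty}{(\kappa YX_n)_\infty(\mu\nu x)_\infty}\cdot\frac{(xq^{-g};Q)_p}{(\mu\nu x/q;Q)_p}.
\]
The $q$-Saalsch\"utz sum \cite[(II.12)]{GR04} can be written as
\[
\sum_p\varphi_{Q,a,b}(p\mid\ell)\frac{(x/a;Q)_p}{(xb/a;Q)_p}=\frac{(x;Q)_\ell}{(xb/a;Q)_\ell}.
\]
For $a=q^g$ and $b/a=\mu\nu/q$ the right-hand side equals
$\frac{(qYX'_{n-1})_\infty(\mu\nu x)_\infty}{(qx)_\infty(\mu\nu YX'_{n-1})_\infty}$, and the lemma follows.
\end{proof}

Let the first particle be $1$, and let $V_k$ be the space of homogeneous polynomials of degree $k$ in $X_1,\dots,X_N$. Define $\sB_\mu\colon V_k\to V_k$ by comparing coefficients of monomials in $Y_1,\dots,Y_N$ in
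\begin{equation}\label{B_def}
\sB_\mu\prod_{n=1}^N\frac{(\nu Y_nX_n)_\infty}{(Y_nX_n)_\infty}=\prod_{n=1}^NU_\mu(Y_n;X_{n-1},X_n).
\end{equation}
Explicitly, $\sB_\mu\prod_nX_n^{y_n}=\mu^k\prod_n\sum_s\varphi_{q,q/\mu,\nu}(s\mid y_n)X_{n-1}^sX_n^{y_n-s}$. So $\sB_\mu$ is $\mu^k$ times the $q$-Hahn Boson operator with parameters $(q,q/\mu,\nu)$. It is triangular with diagonal entries $\prod_n\bigl[(\nu)_{y_n}^{-1}\prod_{j=1}^{y_n}(\mu-q^j)\bigr]$, hence invertible for $|\mu|<q^k$. Applying Lemma \ref{lemma:local} for $n=N,\dots,1$ gives
\begin{equation}\label{T_on_polynomials}
T=\sB_\kappa\sB_\mu^{-1}\quad\text{on }V_k,\qquad|\mu|<q^k .
\end{equation}

We need two known facts about the Boson operators. Both are rational identities in the parameters, so they hold outside the stochastic range.
\begin{enumerate}[(B1)]
\item The operators $\sB_\mu$ commute, since they have a common complete system of eigenfunctions \cite{BCPS15}.
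\item For $G$ holomorphic near $[q^{k-1},1]$ and $n_1\ge\dots\ge n_k$, let
\[
\mathcal I_G(X_{n_1}\cdots X_{n_k})=(-1)^kq^{\binom k2}\oint\!\cdots\!\oint\prod_{i<j}\frac{w_i-w_j}{w_i-qw_j}\prod_{j=1}^k\Bigl(\frac{1-\nu w_j}{1-w_j}\Bigr)^{n_j}\frac{G(w_j)\,dw_j}{2\pi\ii\,w_j(1-\nu w_j)}.
\]
Here the $w_i$ contour encloses $1$, the $qw_j$ contours for $j>i$, and no other singularities. Then $\mathcal I_1$ is evaluation at $(1,\dots,1)$, and composing $\mathcal I_G$ with $\sB_\mu$ multiplies $G$ by $(\mu-qw)/(1-\nu w)$ \cite[proof of Theorem 1.9]{Cor15}.
\end{enumerate}

\subsection{Self-duality}

Let $\zeta_0=-1$ if $\nu\ge0$, and $\zeta_0=1/\nu$ if $\nu<0$. Let $\chi_n$ be independent integer random variables with
\[
\PP(\chi_n\le m)=\frac{(\nu\zeta_0q^m)_\infty}{(\zeta_0q^m)_\infty},\qquad m\in\Z .
\]
This is a distribution function. For $\nu\ge0$ the factors $(1+\nu q^j)/(1+q^j)$ lie in $(0,1)$ and tend to $\nu$ as $j\to-\infty$. For $\nu<0$ the factors with $j>0$ lie in $(0,1)$ and the factor with $j=0$ vanishes. In both cases $\PP(\chi_n>m)\le Cq^m$. For configurations $h,\tilde h$ independent of the $\chi_n$, put
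\[
\langle h,\tilde h\rangle_N=\max_n\,(h_n+\tilde h_{N-n}+\chi_n).
\]

\begin{theorem}\label{thm:duality}
Assume \eqref{parameters}. If $h'$ and $\tilde h'$ are obtained from $h$ and $\tilde h$ by one time step, then $\langle h',\tilde h\rangle_N\overset d=\langle h,\tilde h'\rangle_N$ for every $N$.
\end{theorem}

The law of $\chi_n$ does not involve $\mu$. So any number of steps, with possibly different values of $\mu$, can be moved one by one from $h$ to $\tilde h$. In particular \eqref{intro_duality} holds.

\begin{proof}
Relabel so that both configurations start at $1$ and the pairing is $\langle\cdot,\cdot\rangle_{N+1}$. We may assume $N\ge1$, as otherwise both sides are $-\infty$. With $\zeta=\zeta_0q^r$,
\[
\PP\bigl(\langle h,\tilde h\rangle_{N+1}\le r\bigr)=D(\zeta):=\prod_{n=1}^N\frac{(\nu\zeta X_n\tilde X_{N+1-n})_\infty}{(\zeta X_n\tilde X_{N+1-n})_\infty}.
\]
We must show $TD=\tilde TD$, where a tilde marks operators acting on $\tilde h$.

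Let $D_k$ be the coefficient of $\zeta^k$ in $D$. For $Y_n=\zeta\tilde X_{N+1-n}$ the right-hand side of \eqref{B_def} is symmetric under $X\leftrightarrow\tilde X$. Hence $\sB_\mu D_k=\tilde\sB_\mu D_k$. For small $\mu,\kappa$, \eqref{T_on_polynomials} and (B1) give
\[
TD_k=\sB_\kappa\tilde\sB_\mu^{-1}D_k=\tilde\sB_\mu^{-1}\tilde\sB_\kappa D_k=\tilde TD_k .
\]
By $(\star)$, each Taylor coefficient in $(\mu,\kappa)$ of $TD-\tilde TD$ is a finite combination of values of $D$. It is therefore holomorphic in $\zeta$ near $(-\infty,0]$, and we have just shown that its expansion at $\zeta=0$ vanishes. So it vanishes at $\zeta=\zeta_0q^r$. There $D$ is bounded, and $(\star)$ gives $TD=\tilde TD$ in the whole bidisc.
\end{proof}

\subsection{Fredholm determinant}

Start from the step configuration at $1$ and make finitely many steps, with parameters $\mu_1,\mu_2,\ldots$ in place of $\mu$. Let $h_N$ be the final height, and put
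\[
F(w)=\frac{(\nu w)_\infty^{N-1}}{(w)_\infty^N}\prod_s\frac{(\mu_s/w)_\infty}{(\kappa/w)_\infty},\qquad
\Theta(x)=\sum_{m\in\Z}\frac{x^m}{1+q^m}=\frac12+\sum_{n\ge0}(-1)^n\Bigl(\frac{q^nx}{1-q^nx}+\frac{q^{n+1}}{x-q^{n+1}}\Bigr).
\]
The first series for $\Theta$ converges for $q<|x|<1$. The second continues it to $x\ne0$, with simple poles at $q^\Z$.

\begin{proposition}\label{prop:fredholm}
For $r\in\Z$, the expectation $\E\bigl[1/(-q^{r-h_N})_\infty\bigr]$ equals
\begin{equation}\label{series}
\mathcal D_r[\Theta]:=\sum_{k\ge0}\frac{(-1)^k}{k!}\oint\!\cdots\!\oint\det\Bigl[\frac1{v_i-w_j}\Bigr]_{i,j=1}^k\prod_{i=1}^k\frac{F(v_i)}{F(w_i)}\Bigl(\frac{w_i}{v_i}\Bigr)^r\Theta\Bigl(\frac{w_i}{v_i}\Bigr)\frac{dv_i\,dw_i}{(2\pi\ii)^2w_i}.
\end{equation}
The contours are circles with $\max(\mu_s,|\kappa|,q|v|)<|w|<|v|<1$.
\end{proposition}
\begin{proof}
Both sides are holomorphic for $|\mu_s|,|\kappa|<1$, by $(\star)$ and Hadamard's inequality. So we may assume $|\mu_s|,|\kappa|<q^3$. Let $f(w)=F(w)/F(qw)$ and $(\sQ u)(w)=u(qw)$. Let $\Pi$ take the principal part at $w=1$, and let $\mathcal R$ be the span of $(w-1)^{-j}$, $1\le j\le N$.

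\smallskip\noindent\textbf{Step 1} (A finite determinant).
By \eqref{T_on_polynomials} and (B2), for small parameters $\E X_N^k=\mathcal I_G(X_N^k)$ with $G(w)=\prod_s\frac{\kappa-qw}{\mu_s-qw}$. The one-variable factor in this integral is $f(w)\,dw/(2\pi\ii w)$. By \cite[Proposition 3.3]{BCS14}, the formal series $\sum_k\zeta^k\,\E X_N^k/(q)_k$ is the Fredholm determinant, on a small circle around $1$, of the kernel
\[
\sum_{n\ge1}\zeta^n\frac{F(w)}{F(q^nw)}\frac1{q^nw-w'} .
\]
Integration against the Cauchy kernel takes the principal part at $1$. So as series in $\zeta$,
\begin{equation}\label{finite_det}
\E\frac1{(\zeta X_N)_\infty}=\det(I+\Pi\mathcal A)_{\mathcal R},\qquad
\mathcal A=F\,\frac{\zeta\sQ}{1-\zeta\sQ}\,F^{-1}.
\end{equation}
For $\zeta<0$, let the middle factor of $\mathcal A$ act on Laurent series in $q^3<|w|<1$ by multiplying $w^m$ by $\zeta q^m/(1-\zeta q^m)$. For $u\in\mathcal R$, each Taylor coefficient of $u/F$ in the parameters has finitely many negative powers of $w$. Hence the Taylor coefficients of both sides of \eqref{finite_det} are holomorphic in $\zeta$ near $(-\infty,0]$. As in the proof of Theorem \ref{thm:duality}, \eqref{finite_det} therefore holds numerically at $\zeta=-q^r$.

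\smallskip\noindent\textbf{Step 2} (Passing to a circle around $0$).
Fix $\varrho\in(q,1)$. Let $P_+$ project $L^2(|w|=\varrho)$ onto the closed span $H_+$ of the nonnegative powers. For $u\in H_+$, the function $y=\mathcal Au$ is meromorphic in $q^3<|w|<\varrho/q$, its only pole is at $1$, and $y=\zeta f\,\sQ(u+y)$.

Let $P'$ take the nonnegative part of a Laurent series in $1<|w|<\varrho/q$, so that $P_+y=\Pi y+P'y$. Define $J=P'f\sQ$ on $H_+$. It is trace class because it maps boundedly into functions holomorphic on a larger disc. The function $f$ is holomorphic for $|w|>1$ and vanishes at infinity. Thus $J$ strictly lowers the degree of polynomials, which gives $\det(I-\zeta J)=1$, and also $P'y=\zeta J(u+P_+y)$. The last identity says
\[
(I-\zeta J)(I+P_+\mathcal A)=I+\Pi\mathcal A\quad\text{on }H_+.
\]
So \eqref{finite_det} equals $\det(I+P_+\mathcal A)_{H_+}$.

\smallskip\noindent\textbf{Step 3} (Expansion).
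In the basis $w^{-m}$, $m\in\Z$, the middle factor of $\mathcal A$ is diagonal with entries $-\phi(m)$, where $\phi(m)=1/(1+q^{m-r})$. The operator $\phi F^{-1}P_+$ is trace class, since its matrix entries in the normalized basis are absolutely summable. Our determinant is therefore $\det(I-\phi K)$, where $K=F^{-1}P_+F$ has matrix
\begin{equation}\label{kernel}
K(m,m')=\oint\!\!\oint\frac{F(v)}{F(w)}\frac{w^m}{v^{m'}}\frac{dv\,dw}{(2\pi\ii)^2w(v-w)} .
\end{equation}
Expanding the determinant and summing over the indices gives \eqref{series}.
\end{proof}

\section{One-point asymptotics}\label{sec:asymptotics}

From now on we also allow the \emph{reference model} $q=\nu=\kappa=0$, and count it under case (II). It is geometric last passage percolation. For it Lemma \ref{lemma:weights} is elementary, and Theorem \ref{thm:duality} holds with $\chi_n=0$ by reversing paths.

\subsection{Descent contours}

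\begin{lemma}\label{lemma:contours}
We have $\gamma>0$. There are arcs $\Gamma_+,\Gamma_-$ which cross the strip $0<\im u<\pi$, starting from $0$ and meeting only there, such that $\pm\re S(u)\le-c|u|^3$ on $\Gamma_\pm$ for some $c>0$. They leave $0$ at angles in $(\frac\pi6,\frac\pi2)$ and $(\frac\pi2,\frac{5\pi}6)$, respectively.

In case \textup{(I)} they are graphs over $\im u$, at horizontal distance less than $\log(1/q)$. In case \textup{(II)} the point $ze^u$ ends in $(-\infty,-1)$ on $\Gamma_+$ and in $(-1,0)$ on $\Gamma_-$, away from the zeros and poles of $F$.
\end{lemma}
\begin{proof}
Given the angles and $\gamma>0$, it is enough to have $\pm\re S<0$ on $\Gamma_\pm\setminus\{0\}$.

\smallskip\noindent\textbf{Proof of case (I).}
We have
\[
A(u)=\sum_{j\ge0}\int_{\nu q^jz}^{q^jz}\frac{e^u\,dy}{1-ye^u},\qquad
B(u)=-\sum_{j\ge0}\int_{\kappa q^j/z}^{\mu q^j/z}\frac{e^{-u}\,dy}{1-ye^{-u}} .
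\]
After the substitutions $y=e^{-c}$ and $y=e^c$, both become integrals of $\frac12\coth\frac{c-u}2$ plus a constant against positive measures. Hence, for a finite positive measure $m\neq0$ supported away from $0$,
\[
S(u)=\int_\R\bigl(k_c(u)-u\bigr)\,m(dc),\qquad k_c(u)=(\cosh c-1)\Bigl(\coth\frac{c-u}2-\coth\frac c2\Bigr).
\]
The derivative $k_c'(u)=\frac{\cosh c-1}{\cosh(c-u)-1}$ has positive second derivative at $0$, so $\gamma>0$.

Write $u=a+\ii\theta$. We claim that for each $\theta\in(0,\pi]$ the function $\re S$ has exactly one zero $a(\theta)$ in the interval $I_\theta=\{a:\cos\theta\cosh a<1\}$, and that $\partial_a\re S<0$ there.

If $\theta\ge\pi/2$, then $I_\theta=\R$ and $\re k'_c<0$. So $\partial_a\re S<-m(\R)$, which gives the claim.

Let $\theta<\pi/2$. Put $\omega=\cos\theta$, $s=c-a$, and $G(a)=a-\omega\sinh a$, so that $I_\theta=\{G'>0\}$. From $\re\coth\frac{s-\ii\theta}2=\frac{\sinh s}{\cosh s-\omega}$ we get
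\[
a-\re k_c=G+\frac{G'\sinh s+\sin^2\theta\,\sinh a}{\cosh s-\omega}.
\]
At the two endpoints of $I_\theta$ this has the sign of $a$, so a zero exists. For the rest of the claim it suffices to show that
\[
\frac{a-\re k_c}{G'}=\frac G{G'}+R,\qquad R=\frac{\sinh s+V}{\cosh s-\omega},\quad V=\frac{\sin^2\theta\,\sinh a}{G'},
\]
has positive $a$-derivative on $I_\theta$ for every $c$. Since $GG''\le0$ there, $(G/G')'\ge1$. Next,
\begin{equation}\label{R_derivative}
(\cosh s-\omega)^2\,\partial_aR=(V'+\omega)\cosh s+V\sinh s-(1+\omega V').
\end{equation}
A direct computation gives $V'=\sin^2\theta\,(\cosh a-\omega)/G'^2$ and $1+V^2/\sin^2\theta=(\cosh a-\omega)^2/G'^2$. Since $G'\le1-\omega\le\sin^2\theta$, it follows that $V'^2\ge1+V^2/\sin^2\theta$. Equivalently, $(V'+\omega)^2-V^2\ge(1+\omega V')^2$. Minimizing over $s$ now shows that \eqref{R_derivative} is nonnegative, and the claim is proved.

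By the implicit function theorem, $a(\theta)$ is smooth on $(0,\pi]$. As $\theta\to0$ we have $|a|\le\theta(1+o(1))$ on $I_\theta$, and $\re S=\frac\gamma3a(a^2-3\theta^2)+O(\theta^4)$. So $a(\theta)=O(\theta^2)$ and $a'(\theta)\to0$. Take $\Gamma_\pm=\{a(\theta)\pm\eta\theta+\ii\theta\}$ with small $\eta>0$. Between these arcs $\partial_a\re S<0$. Near $0$ this holds because $S'(u)\sim\gamma u^2$, and elsewhere it holds by compactness.

\smallskip\noindent\textbf{Proof of case (II).}
Put $w=ze^u$. Up to constants, $S'(u)$ is a sum of terms $r_x/(w-x)$, where
\[
r_x=-\rho x\ \ (x=q^{-j}),\qquad r_x=\rho x\ \ (x=q^{-j}/\nu),\qquad r_x=x\ \ (x=\mu q^j),\qquad r_x=-x\ \ (x=\kappa q^j).
\]
Terms with $x=0$ or $x=\infty$ are absent. Since $S'(0)=0$,
\[
\mathcal N(w):=\frac{w+1}{w-z}\,S'(u)=\sum_x\frac{r_x\,(w+1)}{(x-z)(w-x)} .
\]
In all four families the residue $r_x(x+1)/(x-z)$ is negative. So $\im\mathcal N>0$ in the upper half-plane and $\mathcal N'(z)>0$. The latter gives $\gamma>0$.

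We have $dS=\mathcal N\,dW$ with $W=(1+z)\log(w+1)-z\log w$. The only critical point of $W$ is $z$, and $|\re W|\to\infty$ at $0,-1,\infty$. So the two level arcs of $\re W$ which leave $z$ at angles $\pi/4$ and $3\pi/4$ end on the real axis. Along the first arc $\im W$ increases from $0$, so this arc ends in $(-\infty,-1)$, where $\im W=\pi$. Along the second $\im W$ decreases, so it ends in $(-1,0)$, where $\im W=-\pi z$. On both arcs $d\re S=-\im\mathcal N\,d\im W$, which gives the required signs. A small displacement of the endpoints avoids the zeros and poles of $F$.
\end{proof}

\subsection{BBP limit}

A \emph{critical step with drift $b\in\R$} is a time step in which $\mu$ is replaced by $ze^{\eps b}$. It satisfies \eqref{parameters} for small $\eps$.

\begin{proposition}\label{prop:BBP}
Start from the step configuration at $1$. Make, in any order, $t$ ordinary steps and $k\ge0$ critical steps with fixed drifts $b_1,\dots,b_k$. Suppose that $\gamma\eps^3t\to\tau>0$ and $\delta(N-\rho t)\to y$. Then $\eps(h_N-\alpha N-\beta t)$ converges in distribution, and the limit depends only on $\tau,y,b_1,\dots,b_k$.
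\end{proposition}
\begin{proof}
Fix $\mathsf r\in\R$ and let $r=\lfloor\alpha N+\beta t+\mathsf r/\eps\rfloor$. The function $m\mapsto1/(-q^m)_\infty$ is the distribution function of a fixed random variable. By Proposition \ref{prop:fredholm}, it is enough to show that $\mathcal D_r[\Theta]$ converges to a continuous distribution function of $\mathsf r$ which depends only on $\tau,y,b$.

In case (II) we may replace $\Theta$ by $\Theta_0(x)=1/(1-x)$. Indeed, \eqref{kernel} is then the correlation kernel of the points $\lambda_i-i+1$ under a Schur measure with nonnegative specializations \cite{Oko01}. Thus $\mathcal D_r[\Theta_0]=\PP(\lambda_1<r)$. Also $\mathcal D_r[\Theta]=\E\prod_i(1+q^{r-\lambda_i+i-1})^{-1}$, which lies between $\E[1/(-q^{r-\lambda_1})_\infty]$ and $\E[1/(1+q^{r-\lambda_1})]$. In the reference model $h_N\overset d=\lambda_1$ \cite{Joh00}.

Choose $c_+>c_->\max_jb_j$. Deform the contours to $v=ze^{u+\eps c_+}$, $u\in\Gamma_+\cup\overline{\Gamma}_+$, and $w=ze^{u+\eps c_-}$, $u\in\Gamma_-\cup\overline{\Gamma}_-$. No singularity is crossed. In case (II) this follows from the position of the endpoints. In case (I), $F^{\pm1}$ is singular only on $[0,\infty)$. There we interpolate $\log|v|$ and $\log|w|$ linearly at each argument, which keeps $q<w/v<1$ whenever $w/v$ is positive.

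Up to a factor independent of $u$, the function $F(ze^u)e^{-ru}$ equals
\[
\exp\Bigl\{tS(u)+(N-\rho t)\bigl(A(u)-A(0)-\alpha u\bigr)-\bigl(\tfrac{\mathsf r}\eps+O(1)\bigr)u\Bigr\}\frac1{(\nu ze^u)_\infty}\prod_{j=1}^k\frac{(e^{\eps b_j-u})_\infty}{\eps\,(\kappa e^{-u}/z)_\infty}.
\]
For $u=\eps\tilde v$ this converges to a constant multiple of
\[
\mathcal F(\tilde v)=e^{\tau\tilde v^3/3+y\tilde v^2-\mathsf r\tilde v}\prod_j(\tilde v-b_j).
\]
On the contours, the shift by $\eps c_\pm$ and the terms other than $tS$ change the exponent by $O(1+|\tilde v|^2)$. By Lemma \ref{lemma:contours}, the expression is $O(e^{-c|\tilde v|^3})$ on the $v$ contour, and its reciprocal obeys the same bound on the $w$ contour.

The contours diverge transversally near $z$, so $1/(v-w)$ is $O(1/\eps)$. So is $\Theta(w/v)$ in case (I), and $\Theta_0(w/v)$ in case (II). Each of these two functions is $1/(1-w/v)+O(1)$ near $w=v$. By Hadamard's inequality the $n$-th term of the series is at most $C^nn^{n/2}/n!$. Dominated convergence gives the limit
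\[
\sum_{n\ge0}\frac{(-1)^n}{n!}\int\!\cdots\!\int\det\Bigl[\frac1{\tilde v_i-\tilde w_j}\Bigr]\prod_{i=1}^n\frac{\mathcal F(\tilde v_i)}{\mathcal F(\tilde w_i)}\frac{d\tilde v_i\,d\tilde w_i}{(2\pi\ii)^2(\tilde v_i-\tilde w_i)} .
\]
The contours are wedges with vertices $c_\pm$, and by Cauchy's theorem their exact angles do not matter. Up to an affine change of $\mathsf r$, this is a BBP distribution function \cite{BBP05}.
\end{proof}

\section{Comparison without coupling}\label{sec:comparison}

\subsection{The rescaled pairing}

Fix $\tau>0$ and integers $t,N_0$ depending on $\eps$, with $\gamma\eps^3t\to\tau$ and $|N_0-\rho t|\le1$. The \emph{profile} of a configuration $h$ is the function $\delta n\mapsto\eps(h_n-\alpha n)$. For a function $\ff$ which equals $-\infty$ near $-\infty$, let
\[
h^\ff_n=\max_{m\le n}\,\lceil\alpha m+\ff(\delta m)/\eps\rceil .
\]
This is the smallest configuration whose profile dominates $\ff$ on $\delta\Z$. Define
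\[
\mathcal P\ff(\delta n)=\eps\bigl(h^\ff_{n+N_0}(t)-\alpha(n+N_0)-\beta t\bigr),\qquad
Z(\ff,\fg)=\eps\bigl(\langle h^\ff(t),h^\fg\rangle_{N_0}-\alpha N_0-\beta t\bigr).
\]
If the $\chi_n$ are replaced by zero, then $Z(\ff,\fg)$ is within $\eps$ of $\max_{x\in\delta\Z}(\mathcal P\ff(x)+\fg(-x))$. We have the following properties.
\begin{enumerate}[(Z1)]
\item $Z(\ff,\fg)\overset d=Z(\fg,\ff)$.
\item If $\ff\le\max_i\ff_i$, then $\PP(Z(\ff,\fg)>r)\le\sum_i\PP(Z(\ff_i,\fg)>r)$. In particular, $Z$ is stochastically increasing in $\ff$.
\item For $c\in\R$, the law of $Z(\ff+c,\fg)$ lies between those of $Z(\ff,\fg)+c\pm\eps$.
\end{enumerate}
Indeed, (Z1) is Theorem \ref{thm:duality}. The analogues of (Z2) and (Z3) for the second argument hold by definition, and (Z1) transfers them to the first.

\subsection{Critical steps}

Let $\mathcal B_j$ be independent Brownian motions with variance $2$ and drifts $2b_j$. Define the last passage value
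\[
\mathcal M_b(s)=\max_{0=s_0\le\dots\le s_k=s}\ \sum_{j=1}^k\bigl(\mathcal B_j(s_j)-\mathcal B_j(s_{j-1})\bigr).
\]

\begin{lemma}\label{lemma:brownian}
Apply $k\ge1$ critical steps with drifts $b_1,\dots,b_k$ to the step configuration at $0$. The resulting profile $\ff^\eps$ converges in distribution to $\mathcal M_b$, locally uniformly on $[0,\infty)$. Moreover, $\max_{0\le n\le\eps^{-4}}\ff^\eps(\delta n)/(1+\delta n)$ is tight from above.
\end{lemma}
\begin{proof}
We use induction on $k$. Let $h\to h'$ be the last step, and put $D=\log^2\eps$. By Lemma \ref{lemma:weights}(b,c), we can construct along with $h'$ a random walk $W$, independent of $h$, with $W_0=0$ and increments of law $\pi_{ze^{\eps b_k}}$, so that the following holds with probability tending to $1$. For all $n\le\eps^{-4}$, both $\xi_n$ and $W_n-W_{n-1}$ are at most $D$, and they are equal whenever $h'_{n-1}\ge h_n+D$. The profile of $W$ converges to $\mathcal B_k$.

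Put $X=h'-W$ and $Y=h-W$. On the above event $X\ge Y$, and for each $n$ either $X_n=X_{n-1}$ or $X_n\le Y_n+2D$. Hence for $m\le n$,
\begin{equation}\label{reflection}
X_n\le\max_{i\le n}Y_i+2D,\qquad X_n\le X_m+\max_{m\le i\le n}(Y_i-Y_m)+2D .
\end{equation}
The first bound, the induction hypothesis, and Doob's inequality for $W$ on dyadic blocks give the tightness claim.

Let $k=1$. All gaps of $h$ vanish, so $\xi_n$ has law $\psi_{\kappa q^\ell/\mu,\nu}$ with $\mu=ze^{\eps b_1}$. It is positive with conditional probability bounded below. With high probability $h'$ thus reaches $D$ within $D^2$ sites, and from then on $X$ is constant. So $|X|\le D^3$, which proves the claim.

Let $k>1$ and $n=\lfloor s/\delta\rfloor$. By Theorem \ref{thm:duality},
\[
\max_{i\le n}(h_i'+\chi_i)\overset d=\max_{i\le n}(h_i+\tilde h_{n-i}+\chi_i),
\]
where $\tilde h$ is the step configuration after one critical step. The $\chi_i$ affect both sides by $O(D)$ with high probability. By the case $k=1$ and time reversal of Brownian motion, $\eps(h_n'-\alpha n)\to\mathcal M_b(s)$ in distribution. The upper bound on $\eps(h'_n-\alpha n)$ given by \eqref{reflection} has the same limit law. The difference of two ordered variables with the same limit law tends to zero in probability. Thus $\eps(X_n-\max_{i\le n}Y_i)\to0$ for each $s$. The second bound in \eqref{reflection} and the tightness of the modulus of continuity of $\eps Y$ make this locally uniform.
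\end{proof}

\subsection{Tail bound}

Let $\fe_I$ equal $0$ on $I$ and $-\infty$ elsewhere, and write $\fe_i=\fe_{[i,i+1]}$.

\begin{lemma}\label{lemma:tail}
For every $C>0$ there is $C'$ such that for all small $\eps$, all $i,j\in\Z$, and all $r\in\R$,
\[
\PP\bigl(Z(\fe_i,\fe_j)>r-C|i+j|\bigr)\le C'e^{-r/2}.
\]
\end{lemma}
\begin{proof}
We may assume $r\ge0$. We may also assume $N:=N_0-\lceil i/\delta\rceil-\lceil j/\delta\rceil\ge0$, as otherwise $Z=-\infty$. Define $b$ by $2b+1=\pm(C+2)$, with the sign of $i+j$. Put $z_1=ze^{\eps(b+1)}$ and $z_2=ze^{\eps b}$.

\smallskip\noindent\textbf{Step 1} (Comparison).
Let $h$ have first particle $-M$ and $h_0=0$. Let its gaps $h_n-h_{n-1}$ be independent, with law $\pi_{z_1}$ for $n\le0$ and $\pi_{z_2}$ for $n\ge1$. Let $\tilde h$ be the step configuration at $0$ after a critical step with drift $b-1$. With probability at least $1/2$, both profiles exceed a fixed constant on $[0,1]$. Translate them by $\lceil i/\delta\rceil$ and $\lceil j/\delta\rceil$ sites, apply (Z2) and (Z3), and move the critical step to $h$ by duality. For a constant $K$ and all $M$ and $x$ we get
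\begin{equation}\label{tail_comparison}
\PP(Z(\fe_i,\fe_j)>x)\le2\,\PP\Bigl(\eps\bigl(\max_{n\le N}(H_n+\chi_n)-\alpha N-\beta t\bigr)>x-K\Bigr).
\end{equation}
Here $H$ is obtained from $h$ by $t$ ordinary steps and the critical one.

\smallskip\noindent\textbf{Step 2} (The limit $M\to\infty$).
For $n\le0$, the vector of the $t+1$ jumps of particle $n$ is a Markov chain in $n$. By Lemma \ref{lemma:weights}(d) it has an invariant law of full support: the product of the laws $\pi'_{z_1}$, each taken with the $\mu$ of its step. The zero vector can be reached from any state in one move, because $\mathbf P_{\ell,g}(0)>0$ for $g\ge\ell$. So the chain is irreducible, aperiodic, and positive recurrent.

Couple it, together with the gaps, to the stationary chain, so that the two agree after a tight number of sites. In the stationary chain the gaps of $H$ at $n\le0$ are independent with law $\pi_{z_1}$. The heights at the sites before the coupling time tend to $-\infty$. Letting $M\to\infty$, we may therefore assume in \eqref{tail_comparison} that the system is stationary on all of $n\le0$. A union bound then gives, for $x\ge0$,
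\begin{equation}\label{chi_bound}
\PP\bigl(\max_{n\le N}(H_n+\chi_n)>H_N+x\bigr)\le C''(N+1)q^x .
\end{equation}

\smallskip\noindent\textbf{Step 3} (An exponential moment).
We use the change of measure of \cite{Rai00}, \cite{EJS20}. Write $e^{\eps H_N}=(z_1/z_2)^{H_0}(z_1/z_2)^{H_N-H_0}$. The first factor tilts the jumps of particle $0$ from $\pi'_{z_1}$ to $\pi'_{z_2}$. Under the tilted law, Lemma \ref{lemma:weights}(d) shows that $H_N-H_0$ is a sum of $N$ independent $\pi_{z_2}$ variables. With the notation $[G]=G(\eps(b+1))-G(\eps b)$, this gives
\[
\E e^{\eps H_N}=\exp\bigl(N[A]+t[B]+[B_*]\bigr),
\]
where $B_*$ is the function $B$ of the critical step. Now $e^{[B_*]}\to2$ and $t[S]=O(1)$. Also $[A]-\eps\alpha=\delta(2b+1+O(\eps))$ and $N-\rho t=-(i+j)/\delta+O(1)$. Hence
\[
\E e^{\eps(H_N-\alpha N-\beta t)}\le C''e^{-(C+1)|i+j|}.
\]
Apply \eqref{chi_bound} with $\eps x=1+|i+j|+r/2$, noting that $N\le C''\eps^{-3}(1+|i+j|)$. Markov's inequality completes the proof.
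\end{proof}

Write $\ff_R=\ff+\fe_{[-R,R]}$. The next statements are uniform in small $\eps$ and in the functions $\ff,\fg$.

\begin{corollary}\label{cor:localization}
Let $\ff,\fg\le C(1+|x|)$.
\begin{enumerate}[\rm(a)]
\item Suppose that both functions equal $-\infty$ on $(-\infty,-C)$, or that $\fg=-\infty$ outside $[-C,C]$. Then $Z(\ff,\fg)$ is tight from above, and for each $r$,
\[
0\le\PP(Z(\ff,\fg)>r)-\PP(Z(\ff_R,\fg_R)>r)\to0\quad\text{as }R\to\infty.
\]
\item $\sup_x(\mathcal P\ff(x)-(C+1)|x|)$ is tight from above.
\item If $\fg=-\infty$ outside $[-C,C]$, then $Z(\ff,\fg)$ and $\max_x(\mathcal P\ff(x)+\fg(-x))$ have the same limits in distribution.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Dominate $\ff$ by the maximum of $\fe_i+C(2+|i|)$ over the intervals meeting its support, and do the same for $\fg$. The pairs which occur satisfy $|i|+|j|\le|i+j|+O(1)$. Apply (Z2) in both arguments, and Lemma \ref{lemma:tail} with $C+1$. The pair $(i,j)$ contributes $O(e^{-(r+|i|+|j|)/2})$, which is summable.

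(b) In the same way,
\[
\PP\bigl(Z(\ff,\fe_j)>r+(C+1)|j|\bigr)\le C'\sum_ie^{-(r+|j|+|i+j|)/2}.
\]
With conditional probability at least $1/2$, the variable $Z(\ff,\fe_j)+1$ is at least the maximum of $\mathcal P\ff$ over $[-j-1,-j]$. Now sum over $j$.

(c) There are $O(\eps^{-3})$ sites with $|x|\le1/\eps$, so on these the $\chi_n$ change the maximum by $o(1)$ in probability. At the other sites the profile of $h^\fg$ at $-x$ is at most $-c|x|/\eps$. By (b) and the exponential tail of $\chi_n$, their contribution tends to $-\infty$.
\end{proof}

\section{Convergence}\label{sec:convergence}

\subsection{Identification of the limit}

Let
\[
Z_\infty(\ff,\fg)=\sup_{x,y}\bigl(\ff(x)+\mathcal L(x,0;y,\tau)+\fg(-y)\bigr).
\]
Let $\mathcal C_{x_0}$ consist of the functions which are continuous on $[x_0,\infty)$, bounded above by a linear function, and equal to $-\infty$ to the left of $x_0$. A \emph{narrow wedge} is a function $c+\fe_{\{x_0\}}$. Before the limit, we place it at arbitrary lattice points converging to $x_0$.

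\begin{proposition}\label{prop:identification}
If each of $\ff,\fg$ belongs to some $\mathcal C_{x_0}$ or is a narrow wedge, then $Z(\ff,\fg)\to Z_\infty(\ff,\fg)$ in distribution.
\end{proposition}
\begin{proof}
We treat $\ff\in\mathcal C_{x_0}$ and $\fg\in\mathcal C_{y_0}$. If one of the arguments is a narrow wedge, it corresponds to a step configuration and is kept fixed throughout, with no critical steps applied to it. Steps 2--4 adapt the argument of \cite{Vir20}.

\smallskip\noindent\textbf{Step 1} (A limit functional).
Let $\vartheta$ be bounded, nondecreasing, and Lipschitz, and put $\Phi_\eps(\ff,\fg)=\E\,\vartheta(Z(\ff,\fg))$. By (Z2) and (Z3), $\Phi_\eps(\ff_R,\fg_R)$ is monotone, and it is Lipschitz in the uniform norm up to an error $O(\eps)$. By separability and Corollary \ref{cor:localization}(a), every sequence $\eps\to0$ has a subsequence along which $\Phi_\eps(\ff_R,\fg_R)$ and $\Phi_\eps(\ff,\fg)$ converge for all integers $R$ and all $\ff,\fg$.

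Call the limit $\Phi$. It is monotone, and it is continuous under locally uniform convergence with a common linear upper bound. Moreover, $\Phi_\eps(\ff^\eps,\fg^\eps)\to\Phi(\ff,\fg)$ whenever the arguments converge in this sense.

Geometric last passage percolation converges to $\mathcal L$ uniformly on compact sets \cite{DV21b}. For $z=\sqrt\mu$ our scaling constants coincide with those used there in the diagonal direction. So for the reference model the limit is $\Phi_\infty=\E\,\vartheta(Z_\infty)$. We must show that $\Psi:=\Phi-\Phi_\infty$ vanishes.

\smallskip\noindent\textbf{Step 2} (Brownian data).
Apply $k$ and $k'$ critical steps to two step configurations, placed at $x_0$ and $y_0$ with rescaled heights $c$ and $c'$. Insert the two independent profiles into $Z$. Only their first $O(\eps^{-3})$ sites matter.

By duality, all the critical steps can be moved to the first argument. Then $Z$ has the law of $c+c'+\eps(h_N-\alpha N-\beta t)+o(1)$ in the setting of Proposition \ref{prop:BBP}, with $y=-x_0-y_0$. So its limit law is the same as in the reference model. By Lemma \ref{lemma:brownian} and Step 1,
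\begin{equation}\label{BBP_matching}
\E\,\Psi\bigl(c+\mathcal M_b(\cdot-x_0),\,c'+\mathcal M'_{b'}(\cdot-y_0)\bigr)=0
\end{equation}
for all $b\in\R^k$ and $b'\in\R^{k'}$, where $\mathcal M'$ is an independent copy of $\mathcal M$.

\smallskip\noindent\textbf{Step 3} (Inversion).
Let $\mathbf H$ be a $k\times k$ Hermitian Brownian motion whose diagonal entries have variance $2$. Let $W_m(s)$ be the last passage value over $[0,s]$ across the last $m$ of $k$ driftless Brownian motions of variance $2$. We use two classical identities of processes.
\begin{itemize}
\item $\mathcal M_b(s)$ has the law of the top eigenvalue of $\mathbf H(s)+2s\operatorname{diag}(b)$ \cite{OY02}, \cite{BBO05}.
\item The top eigenvalue of $\mathbf H(s)+\operatorname{diag}(\lambda^k)$ has the law of $\max_j(p_j+W_{k+1-j}(s))$. Here $p_j=\lambda^j_1$ is the largest entry in row $j$ of an independent uniform Gelfand--Tsetlin pattern with top row $\lambda^k$ \cite{War07}.
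\end{itemize}
The process $s\mathbf H(1/s)$ has the law of $\mathbf H$. Hence $\tilde W_m(s)=sW_m(1/s)$ has the law of $W_m$, and $\mathcal M_b$ has the law of
\[
G_p(s)=\max_j\bigl(p_js+\tilde W_{k+1-j}(s)\bigr),
\]
with $p$ read off a uniform pattern with top row $2b$.

We claim that averaging over the pattern is injective, which is a continuous form of a result of \cite{DW08}. Let $U(p)$ be bounded and continuous on $\{p_1\le\dots\le p_k\}$, with zero integral over the patterns with any given top row. Let $U_j(\lambda^j;p_{j+1},\dots,p_k)$ be the integral of $U$ over the rows $1,\dots,j-1$. Then $U_1=U$ and $U_k=0$. Also, $U_j$ is the integral of $U_{j-1}(\,\cdot\,;\lambda_1^j,p_{j+1},\dots,p_k)$ over the box $\prod_{i<j}[\lambda^j_{i+1},\lambda^j_i]$.

Extend this integrand antisymmetrically to $(-\infty,\lambda^j_1]^{j-1}$. The box can then be replaced by $\prod_{i<j}[\lambda^j_{i+1},\lambda^j_1]$. Differentiating in $\lambda^j_2,\dots,\lambda^j_j$ shows that $U_j=0$ implies $U_{j-1}=0$. So $U=0$.

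Applying this to each argument of \eqref{BBP_matching}, we obtain for all deterministic nondecreasing $p,p'$
\begin{equation}\label{G_matching}
\E\,\Psi\bigl(c+G_p(\cdot-x_0),\,c'+G'_{p'}(\cdot-y_0)\bigr)=0 .
\end{equation}

\smallskip\noindent\textbf{Step 4} (The inequality $\Psi\ge0$).
Fix $0<s_1<\dots<s_d$, and let $y_i=\ff(x_0+s_i)$. For large $M$ put $M_i=M+y_i$ and $m_i=\lfloor M_i^2/(2s_i)\rfloor$. Then $m_1>\dots>m_d>m_{d+1}:=0$, and $-M_i/s_i$ increases with $i$. Take $k=m_1$, $c=-M$, and $p_j=-M_i/s_i$ whenever $m_{i+1}<k+1-j\le m_i$. Since $\tilde W_m$ increases with $m$,
\[
c+G_p(s)=\max_i\bigl(-M-M_is/s_i+\tilde W_{m_i}(s)\bigr).
\]
As $m\to\infty$ we have $W_m(s)-2\sqrt{2ms}\to0$ in probability for each $s$, and $W_m(s)\le2\sqrt{2ms}+o(1)(1+s)$ simultaneously for all $s$ \cite[Theorem 3.1, Proposition 4.3]{DV21a}. Therefore, in probability as $M\to\infty$,
\[
c+G_p(s_i)\to y_i,\qquad
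c+G_p(s)\le\max_i\Bigl(y_i-M_i\bigl(\sqrt{s/s_i}-1\bigr)^2\Bigr)+o(1)(1+s).
\]
In particular, $c+G_p(\cdot-x_0)$ has a fixed linear upper bound and is at most $\ff+o(1)$ on compact sets.

Make the same construction for $\fg$, and insert both into \eqref{G_matching}. By monotonicity and Corollary \ref{cor:localization}(a), the upper limit of $\E\Phi$ is at most $\Phi(\ff,\fg)$. The lower limit of $\E\Phi_\infty$ is at least the value of $\Phi_\infty$ on the restrictions of $\ff,\fg$ to the chosen points. Letting these points become dense gives $\Psi(\ff,\fg)\ge0$.

\smallskip\noindent\textbf{Step 5} (Equality).
Take $k=k'=1$, $b=b'=0$, $c=\ff(x_0)$, and $c'=\fg(y_0)$ in \eqref{BBP_matching}. Since $\Psi\ge0$, it vanishes on almost every pair of Brownian paths with these starting points. With positive probability such a path stays within $1/R$ of $\ff$ on $[x_0,R]$ and below $\ff(R)+2+(x-R)$ for $x\ge R$. The same holds for $\fg$. Thus $(\ff,\fg)$ is a locally uniform limit of zeros of $\Psi$ with a common linear upper bound, and $\Psi(\ff,\fg)=0$.
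\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

A \emph{block function} is a maximum of finitely many functions $c+\fe_I$, where each $I$ is a compact interval of positive length. Call a function \emph{simple} if it is a block function or a narrow wedge. Call a family $\ff^\eps\le C(1+|x|)$ with limit $\ff$ \emph{good} if $Z(\ff^\eps,\fg)\to Z_\infty(\ff,\fg)$ in distribution for every simple $\fg$.

\smallskip\noindent\textbf{Step 1} (Simple functions are good).
Let $\ff$ be a block function supported to the right of $x_0$. Choose $\ff^\pm_m\in\mathcal C_{x_0}$, uniformly bounded above, such that $\ff_m^+\downarrow\ff$, $\ff_m^-\le\max(\ff,\fe_{[x_0,\infty)}-m)$, and $\ff_m^-\to\ff$ outside a finite set. Do the same for $\fg$ if it is a block function.

Apply Proposition \ref{prop:identification} to these functions. By (Z2), (Z3), and Corollary \ref{cor:localization}(a), the floor $-m$ has a vanishing effect as $m\to\infty$. By continuity and decay of $\mathcal L$, both $Z_\infty(\ff_m^\pm,\fg_m^\pm)$ tend to $Z_\infty(\ff,\fg)$. Monotonicity now gives the claim.

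\smallskip\noindent\textbf{Step 2} (Good families converge).
Let $\ff^\eps$ be good, and let $\fh_\tau$ be the KPZ fixed point started from $\ff$. By Corollary \ref{cor:localization}(c), for every simple $\fg$,
\[
\max_x\bigl(\mathcal P\ff^\eps(x)+\fg(-x)\bigr)\to\max_x\bigl(\fh_\tau(x)+\fg(-x)\bigr)\quad\text{in distribution.}
\]
Block functions show that the maxima of $\mathcal P\ff^\eps$ over any finitely many intervals converge jointly to those of $\fh_\tau$. Using all rational intervals, we get convergence in UC.

Narrow wedges show that $\mathcal P\ff^\eps(y^\eps)\to\fh_\tau(y)$ in distribution for all lattice points $y^\eps\to y$. This value is at most the maximum over $[y-\eta,y+\eta]$. Since $\fh_\tau$ is continuous, the two limit laws merge as $\eta\to0$. So the difference of the two variables tends to $0$ in probability as $\eps\to0$ and then $\eta\to0$. Hence the values along finitely many such sequences converge jointly with the UC limit. The same then holds for interpolated values.

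\smallskip\noindent\textbf{Step 3} (All initial data are good).
Let $\ff^\eps\to\ff$ be as in the theorem, and let $\fg$ be simple.

For the upper bound, Corollary \ref{cor:localization}(a) lets us replace $\ff^\eps$ by $\ff^\eps_R$. Cover $[-R,R]$ by finitely many closed intervals $I$ of length $\eta$. For small $\eps$, the function $\ff_R^\eps$ lies below the block function
\[
\max_I\bigl(\max(\sup\nolimits_I\ff,-1/\eta)+\eta+\fe_I\bigr).
\]
Apply (Z2) and Step 1, and let $\eta\to0$. This shows that every limit point of $Z(\ff^\eps,\fg)$ is stochastically at most $Z_\infty(\ff,\fg)$.

For the lower bound, take a finite set $E$ on which $\ff$ is finite. For $x\in E$ choose lattice points $x^\eps\to x$ with $\ff^\eps(x^\eps)\to\ff(x)$. By (Z1),
\[
Z(\ff^\eps,\fg)\overset d=Z(\fg,\ff^\eps)\ge\max_{x\in E}\bigl(\mathcal P\fg(-x^\eps)+\ff^\eps(x^\eps)\bigr)-o(1).
\]
By Steps 1 and 2 applied to $\fg$, the right-hand side converges to $Z_\infty(\fg,\ff+\fe_E)\overset d=Z_\infty(\ff+\fe_E,\fg)$. Let $E$ increase to a countable set over which the graph of $\ff$ is dense in the whole graph. Then the last variable increases to $Z_\infty(\ff,\fg)$. So $\ff^\eps$ is good, and Step 2 proves the theorem for one time.

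\smallskip\noindent\textbf{Step 4} (Several times).
By Corollary \ref{cor:localization}(b), $\fh^\eps_{\tau_1}$ obeys a linear upper bound with a tight random constant. Pass to a subsequence and use the Skorokhod representation, so that this constant, the function $\fh^\eps_{\tau_1}$, and its chosen point values converge almost surely.

Up to an additive constant smaller than $\eps$, the function $\fh^\eps_{\tau_1}$ is the profile of a configuration. By the Markov property, the one-time result applies conditionally, with $\tau=\tau_2-\tau_1$, $t=t_2-t_1$, and $N_0=\lfloor\rho t_2\rfloor-\lfloor\rho t_1\rfloor$, where $t_i=\lfloor\tau_i/(\gamma\eps^3)\rfloor$. Since the KPZ fixed point is Markov, induction on the number of times completes the proof.\qed

\appendix
\section{Transition weights: proof of Lemma \ref{lemma:weights}}\label{sec:weights}

Put $d=g-\ell$ and $d^\pm=\max(\pm d,0)$. The factor $\varphi$ in \eqref{weights} vanishes unless $p=d^-+i$ with $0\le i\le\min(\ell,g)$. With $m=L-p$ we have $\xi=i+m$. After cancelling common factors,
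\begin{align}
\varphi&=\frac{(q)_g(q)_\ell}{(q)_p(q)_{\ell-p}(q)_{p+d}}\,\frac{(\mu\nu)_{d^+}}{(\mu\nu)_g}\,q^{id^++\binom i2}\prod_{j=1}^i(q^{d^-+j}-\mu\nu),\label{phi_explicit}\\
\psi&=\frac{(\nu q^g)_m}{(q)_m}\,\frac{(\mu)_\infty(\kappa\nu q^{g+L})_\infty}{(\kappa q^p)_\infty(\mu\nu q^g)_\infty}\prod_{j=0}^{m-1}(\mu-\kappa q^{p+j}).\label{psi_explicit}
\end{align}

\smallskip\noindent\textbf{Part (b).}
These expressions are holomorphic in the bidisc. On compact sets they satisfy $|\varphi|\le C2^iq^{\binom i2}$ and $|\psi|\le C\prod_{j<m}(|\mu|+q^j)$, which gives the bound. At the origin $\psi$ vanishes to order $m\ge L-\ell$.

\smallskip\noindent\textbf{Part (c).}
For $\ell\ge g$ and fixed $g,i,m$, both expressions are holomorphic functions of $y=q^{\ell-g}$ in $|y|\le1$, and they obey the same bounds there. By the Schwarz lemma, the law of $\xi$ is within $C|y|$ of its value at $y=0$. At $y=0$ the generating functions of $i$ and $m$ are
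\[
\frac{(\mu\nu s)_g}{(\mu\nu)_g}\qquad\text{and}\qquad\frac{(\mu\nu q^gs)_\infty(\mu)_\infty}{(\mu s)_\infty(\mu\nu q^g)_\infty}.
\]
Their product is the generating function of $\pi_\mu$.

\smallskip\noindent\textbf{Part (d).}
The transition $(g,\ell)\to(g-\ell+L,L)$ conserves $d$. By \eqref{phi_explicit} and \eqref{psi_explicit}, up to a factor depending only on $p$ and $d$, the product $\pi_z(g)\pi'_z(\ell)\varphi\psi$ equals
\[
\mu^{\ell+L}\,\frac{(\kappa/\mu)_\ell\,(\kappa/\mu)_L}{(q)_{\ell-p}\,(q)_{L-p}}\,(\nu)_{d+\ell+L-p}\,(\kappa\nu q^{d+\ell+L})_\infty .
\]
This expression and the range $d^-\le p\le\min(\ell,L)$ are symmetric in $\ell$ and $L$. So detailed balance holds.

\smallskip\noindent\textbf{Part (a).}
The weights sum to one because $\varphi$ and $\psi$ do. In case (II), \eqref{phi_explicit} and \eqref{psi_explicit} are nonnegative. In case (I), nonnegativity for $\kappa=\nu$ is \cite[Proposition 3.1]{CMP21}. For general $\kappa$ we use Lemma \ref{lemma:local}, whose proof did not use positivity.

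Put $\sigma=\kappa\nu$, $e=|d|$, and $r=\min(\ell,g)$. The terminating ${}_6\phi_5$ sum \cite[(II.21)]{GR04}, with parameters $a=\sigma q^{e-1}$, $b=q^e/x$, $c=\sigma/q$, reads
\[
\frac{(qx)_r}{(\sigma x)_r}=\sum_{k=0}^rw_k\frac{(q^{1-k-e}x)_k}{(\sigma x)_k},\qquad
w_k=\frac{q^{k(k+e)}(q)_r}{(q)_k(q)_{r-k}}\,\frac{(q^{e+k+1})_{r-k}\,(\sigma/q)_k}{(\sigma q^{e+k-1})_k\,(\sigma q^{e+2k})_{r-k}}.
\]
The $w_k$ are nonnegative for $\sigma\le q$.

Let $X_+\ge X_-$ be the two numbers $X_n,X'_{n-1}$, so that $X_+=q^{-e}X_-$ and $X_{n-1}=q^rX_-$. Taking $x=YX_-$, we can rewrite Lemma \ref{lemma:local} as
\[
\E\,\frac{(qYX'_n)_\infty}{(\mu YX'_n)_\infty}=\sum_{k=0}^rw_k\frac{(q^{1-k}YX_+)_\infty(\sigma q^kYX_-)_\infty}{(\kappa YX_n)_\infty(\mu\nu YX'_{n-1})_\infty}.
\]
By \eqref{psi_identity}, we get the same right-hand side if $\xi$ has the law
\[
\sum_kw_k\,\psi_{a_k,b_k}(\xi-k),\qquad a_k=\frac{\kappa q^kX_n}{\mu X_+},\quad b_k=\frac{\nu q^kX'_{n-1}}{X_+}.
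\]
So for each $j$ the two laws have the same moment $\E q^{-j\xi}$ near $\mu=\kappa=0$. Each Taylor coefficient of either law is finitely supported in $\xi$, and is thus determined by its moments. Hence the laws agree on the bidisc. In case (I) we have $a_k,b_k\in[0,1)$, so the second law is nonnegative.\qed

\end{document}
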